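\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Lagrangian exotic spheres and the symmetric square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n>4$ be odd. We give a short proof of the theorem of Abouzaid and Ekholm--Kragh--Smith that the symplectic manifold $T^*\Sigma$ determines the class of a homotopy $n$-sphere $\Sigma$ in $\Theta_n/bP_{n+1}$, up to orientation. A generating function represents the difference of two spheres by a stable homotopy class. A fixed point argument shows that the symmetric square of this class vanishes, and a calculation in Burnside rings then places the class in the image of $J$. No moduli spaces of holomorphic disks are constructed. The argument extends to even dimensions, where it shows that $T^*\Sigma$ determines $\Sigma$ up to diffeomorphism.
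\end{abstract}

\maketitle

\section{Introduction}

Arnold's nearby Lagrangian conjecture predicts that a closed exact Lagrangian in $T^*M$ can be moved to the zero-section by a Hamiltonian isotopy, and hence that the symplectic manifold $T^*M$ determines the smooth manifold $M$. A counterexample to the isotopy statement has been announced \cite{OAI}, but the Lagrangian in it is diffeomorphic to the base. For the question about smooth structures, homotopy spheres are the basic test case.

Write $\Theta_n$ for the group of oriented homotopy $n$-spheres, and $bP_{n+1}$ for the subgroup formed by boundaries of parallelizable manifolds \cite{KM}. We give a new proof of the main theorem of Ekholm, Kragh and Smith \cite{EKS}.

\begin{Theorem}\label{thm:main}
Let $n>4$ be odd and let $\Sigma,\Sigma'\in\Theta_n$. If $T^*\Sigma$ and $T^*\Sigma'$ are symplectomorphic, then $[\Sigma]=\pm[\Sigma']$ in $\Theta_n/bP_{n+1}$.
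\end{Theorem}

The proof in \cite{EKS} has three parts. For $n=4k+1$ it uses Abouzaid's construction of a bounding manifold from perturbed holomorphic disks \cite{Ab}. For $n=4k-1$ it adapts a second such construction \cite{ES}, with the Gauss map controlled by \cite{AK}. A cut-and-paste argument then passes from the standard base to an exotic one. Both constructions rest on long gluing arguments, which make compactified moduli spaces into manifolds and identify their tangent bundles. We use none of this, and the base is an arbitrary homotopy sphere from the start.

Our symplectic input is the existence theorem for generating functions of Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}. \'Alvarez-Gavela \cite{AG} and Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK} used it to represent $[\Sigma]-[\Sigma']$ by a class $y\in\pi_n^s$. Following B\"okstedt and Waldhausen \cite{BW}, they showed that $y$ is divisible by the Hopf class $\eta$. Porcelli and Smith \cite{PS} obtained the same divisibility from Floer homotopy theory. This is the closest earlier work, and we start in the same way. Divisibility by $\eta$ does not give Theorem \ref{thm:main}: it allows $y=\nu^3$ when $n=9$, for instance.

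We add two steps. Let $\lambda$ be the operation on stable cohomotopy that takes a finite set to the set of its two-element subsets, so that $u+\lambda(u)$ is the symmetric square of $u$. First, we compute in two ways the fixed point index of the map exchanging the variables of $F(v)+F(v')$, where $F$ is the generating function. The result is $\lambda(y)=-y$. Second, we show that $\lambda$ is nilpotent on the $2$-primary cokernel-of-$J$ summand of $\pi_n^s$. The reason is that a non-cyclic $2$-group has more than one subgroup of index two. These steps quote classical theorems of homotopy theory, chiefly the Segal conjecture and Sullivan's splitting, which we state where they are used.

The first step is modelled on the lowest stage of the cyclotomic trace \cite{BHM} and on Fuller's treatment of periodic points, see \cite{Crabb}. Operations such as $\lambda$ go back to Segal \cite{SegalOp}, and the units of Burnside rings that appear in the second step were studied by Tornehave \cite{Tor}. We have not found the identity $\lambda(y)=-y$ or the nilpotence statement in the literature.

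The parity of $n$ plays almost no role, and in Section \ref{sec:further} we obtain the following. To our knowledge it was open from $n=10$ on, apart from special dimensions \cite{AG}.

\begin{Theorem}\label{thm:even}
Let $n>4$ be even and let $M$ be a homotopy $n$-sphere. Every Lagrangian homotopy sphere in $T^*M$ is diffeomorphic to $M$.
\end{Theorem}

\section{Nearby Lagrangian homotopy spheres}

In this section we prove the following statement. Applied to the image of the zero-section under a symplectomorphism, it gives Theorem \ref{thm:main}.

\begin{Theorem}\label{thm:lag}
Let $n>4$ be odd, let $M\in\Theta_n$, and let $L\subset T^*M$ be a Lagrangian homotopy sphere. For one of the orientations of $L$ we have $[L]=[M]$ in $\Theta_n/bP_{n+1}$.
\end{Theorem}

For a finite complex $B$ we write $\omega(B)=[B,QS^0]$ for the unreduced stable cohomotopy ring. If $B$ is an oriented homotopy $n$-sphere then $\omega(B)=\Z\oplus\pi_n^s$, and the product of two classes that vanish at a point is zero.

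\subsection{Generating functions}

Let $B$ be an oriented homotopy $n$-sphere, $n>4$. A \emph{sphere family} over $B$ consists of a smooth function $F\colon B\times\R^d\to\R$ and a smooth bundle of pairs $(P,P^-)$ over $B$. Each fiber $P_b\subset\R^d$ is a compact codimension zero submanifold with corners, $P_b^-$ is a union of boundary faces, and we require:
\begin{enumerate}
\item $F_b$ has no critical point on $\partial P_b$, and its downward gradient flow leaves $P_b$ exactly through $P^-_b$, transversely;
\item $X_b=P_b/P_b^-$ is homotopy equivalent to $S^k$, with $k>0$ even.
\end{enumerate}
The spaces $X_b$ form a pointed bundle $X\to B$. Up to fiber homotopy it is glued from trivial bundles over two disks by a map $S^{n-1}\to\Omega^kS^k$. We write the stable class of this map as $1+x$, with $x\in\pi_{n-1}^s$.

Let $Z\subset P$ be the fiberwise critical set. The fiberwise gradient $\nabla F$ has no zeros on $\partial P$, so it defines a class $\chi\in\omega(B)$. When $\nabla F$ vanishes transversely, $\chi$ is the Pontryagin--Thom class of $Z\to B$. By the Poincar\'e--Hopf theorem, the value of $\chi$ at a point is the reduced Euler characteristic of $S^k$. Thus
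\[
\chi=1+y,\qquad y\in\pi_n^s.
\]

For example, let $V\subset B\times\R^d$ be a vector bundle of positive even rank with clutching map $\gamma$. Take $F(v+v')=|v'|^2-|v|^2$ on $V\oplus V^\perp$, with $P=D(V)\times_BD(V^\perp)$ and $P^-=S(V)\times_BD(V^\perp)$. This is a sphere family with $x=J(\gamma)$.

Lagrangians give sphere families through the following result.

\begin{Theorem}[{\cite[Section 1.2]{ACGK}; see also \cite[Section 2]{AG}}]\label{thm:gf}
Let $M$ be a homotopy sphere and $L\subset T^*M$ a closed exact Lagrangian. There is a smooth function $F\colon M\times\R^d\to\R$, equal to the coordinate $v_1$ outside a compact set, such that:
\begin{enumerate}
\item[(a)] for each $b\in M$, zero is a regular value of $F_b$ and $\{F_b\le0\}$ is homotopy equivalent to a sphere;
\item[(b)] in $\{F\le0\}$ the fiberwise gradient vanishes transversely, along a manifold diffeomorphic to $L$.
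\end{enumerate}
\end{Theorem}

This is part of the assertion that $L$ has a generating function of tube type. In \cite{ACGK} the function has the form $v_1+g(b,v_2,\dots,v_d)$ at infinity, and we have taken that expression as a new first coordinate.

\begin{Lemma}\label{lem:family}
Let $L\subset T^*M$ be a Lagrangian homotopy sphere, with $M\in\Theta_n$ and $n>4$. There is a sphere family over $M$ such that, if $y\in\im J$, then $[L]=[M]$ in $\Theta_n/bP_{n+1}$ for one orientation of $L$.
\end{Lemma}

\begin{proof}
Since $H^1(L;\R)=0$, the Lagrangian $L$ is exact and Theorem \ref{thm:gf} applies. For large $R$, let $P$ be the part of $\{F\le0\}$ in $M\times[-R,R]^d$, and let $P^-$ be its face $v_1=-R$. By (a) this is a bundle of pairs satisfying (1). The fiber $P_b$ is a deformation retract of $\{F_b\le0\}$ and $P_b^-$ is a disk, so $X_b$ is homotopy equivalent to a sphere. Replacing $F$ by $F-z^2$ on $P\times[-1,1]$, and adding the faces $z=\pm1$ to $P^-$, suspends $X$ and leaves $Z\cong L$ unchanged. In this way we arrange (2).

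By \cite[Sections 3 and 4]{KM}, homotopy spheres are stably parallelizable, and taking framed bordism classes embeds $\Theta_n/bP_{n+1}$ in $\pi_n^s/\im J$. A stable framing of $M$ identifies $\omega(M)$ with the bordism group of framed $n$-manifolds over $M$. Forgetting the map to $M$ turns the equation $\chi=1+y$ into $[L]=[M]+y$ in $\pi^s_n$, where $L$ is framed, and so oriented, by $\nabla F$.
\end{proof}

\subsection{The symmetric square}

Let $C=\{1,\tau\}$ be the group of order two. For a finite complex $B$ with trivial action, let $\omega_C(B)$ be the equivariant stable cohomotopy ring. Its elements are represented by fiberwise equivariant self-maps of bundles of representation spheres over $B$. We regard $\omega(B)$ as a subring, using trivial actions. We also have the transfer $\tr\colon\omega(B)\to\omega_C(B)$ and the norm $N[g]=[g\wedge g]$, where $\tau$ exchanges the factors. They satisfy
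\begin{equation}\label{eq:norm}
N(u+v)=N(u)+N(v)+\tr(uv).
\end{equation}

By the Segal--tom Dieck splitting \cite[Chapter V]{LMS}, the functor $\omega_C$ is represented by $QS^0\times Q(BC_+)$, the group completion of the groupoid of finite $C$-sets. So by \cite[Proposition 4.1]{SegalCat}, an additive natural transformation from $\omega_C$ to a functor represented by an infinite loop space is determined by its values on finite coverings $T\to B$ with a fiberwise $C$-action. Let
\[
\varepsilon\colon\omega_C(B)\to\omega(B),\qquad \varepsilon[T]=[T/C],
\]
be the transformation given by the identity on $QS^0$ and by collapsing $BC$ to a point. Then $\varepsilon(u)=\varepsilon(\tr u)=u$ for $u\in\omega(B)$. The \emph{symmetric square} of $u$ is $\varepsilon N(u)$, and we put
\[
\lambda(u)=\varepsilon N(u)-u.
\]
For a finite covering $T$, the class $\lambda[T]$ is that of the covering formed by the two-element subsets of the fibers. By \eqref{eq:norm},
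\begin{equation}\label{eq:add}
\lambda(u+v)=\lambda(u)+\lambda(v)+uv.
\end{equation}

We need one further property of $\varepsilon$. Represent $u\in\omega_C(B)$ by a fiberwise equivariant self-map $g$ of $B\times S^W$. Since $g$ commutes with $\tau$, it acts on the mapping torus of $\tau$, which is a bundle of representation spheres over $B\times S^1$. This defines a class $u^\tau\in\omega_C(B\times S^1)$.

\begin{Lemma}\label{lem:twist}
The class $\varepsilon(u^\tau)$ is the pullback of $\varepsilon(u)$ to $B\times S^1$.
\end{Lemma}

\begin{proof}
Both are additive and natural in $u$, so we may take $u=[T]$. Then $u^\tau$ is the class of the mapping torus of $\tau\colon T\to T$, whose quotient by $C$ is $(T/C)\times S^1$.
\end{proof}

\subsection{Exchanging the factors}

We use the fiberwise equivariant fixed point index \cite{Dold,Ulrich,CJ}. For a pointed equivariant fiber map $f$ of a bundle of compact pointed $C$-ENRs, let $\ind(f)\in\omega_C(B)$ be its index minus $1$. This reduced index is homotopy invariant and multiplicative under smash products. For a fiberwise self-map of $B\times S^W$, with $W$ a complex representation, it is the stable class of the map. If $f$ sends a neighborhood of the base section to the base section, and its other fixed points lie in a Euclidean chart, then $\ind(f)$ is the class of the vector field $v-f(v)$ near those points.

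\begin{Proposition}\label{prop:swap}
For every sphere family, $\lambda(y)=-y$ and $y=x\eta$.
\end{Proposition}

\begin{proof}
Let $E=X\wedge_BX$, with $\tau$ exchanging the factors. Locally over $B$ this is equivariantly equivalent to $S^W$, where $W=\R^k\oplus\R^k$. Its stable equivariant self-maps therefore form a free $\omega_C(B)$-module on the identity. So there is a class $t\in\omega_C(B)$ such that $\tau\wedge\id\simeq\id\wedge\, t$ on a suspension of $E$ by a complex representation. It follows that $\ind(\tau)=t\cdot\ind(\id_E)$.

\emph{Step 1: the two indices.} Let $\phi\colon X\to X$ be the downward gradient flow for a short time, stopped at $P^-$. It is homotopic to the identity and sends a neighborhood of the base section to the base section. Its other fixed points form $Z$, and near $Z$ the field $v-\phi(v)$ is homotopic to $\nabla F$ without new zeros. Computing with $\phi\wedge\phi$ gives $\ind(\id_E)=N(\chi)$.

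To compute $\ind(\tau)$ we use $\tau\circ(\phi\wedge\phi)$. A fixed point $(v,v')$ off the base section has $v=\phi(v')$ and $v'=\phi(v)$. Since $F$ decreases along the flow, $v=v'\in Z$. Near these points, the field $(v-\phi(v'),\,v'-\phi(v))$ has antidiagonal component proportional to
\[
(v-v')+(\phi(v)-\phi(v')).
\]
As $\phi$ is $C^1$-close to the identity there, this has positive inner product with $v-v'$ whenever $v\ne v'$. We may thus deform it linearly to $v-v'$ without creating zeros. We may then deform the diagonal component to its value $m-\phi(m)$ at the midpoint $m$ of $v$ and $v'$. Both deformations are equivariant. The result is the product of the field defining $\chi$ with the identity of the antidiagonal, so $\ind(\tau)=\chi$. Hence
\begin{equation}\label{eq:key}
\chi=t\cdot N(\chi)\quad\text{in }\omega_C(B).
\end{equation}

\emph{Step 2: $\varepsilon(t)=1$.} Only the fiber homotopy type of $X$ matters here, so we take $B=S^n$. Then $E$ is glued along the equator by a family $g=g_0\wedge g_0$ of self-maps of $S^W$, and we may take $g$ to be the identity at the base point of $S^{n-1}$. Since $k$ is even, rotating the antidiagonal gives a path $h_\theta$ of equivariant isometries of $W$ from $\id$ to $\tau$.

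Over each hemisphere this path deforms $\tau$ to the identity. In particular $t-1$ vanishes at a point. Along the equator the two deformations give the two paths $h_\theta g$ and $gh_\theta$ from $g$ to $\tau g=g\tau$, and $t$ is the class measuring their difference. That is, if $p\colon S^{n-1}\times S^1\to S^n$ collapses the wedge, then for one orientation of $S^1$ we have
\[
p^*(t)\cdot[g]=[h_\theta^{-1}gh_\theta]=[g]^\tau .
\]
The second equality holds because $h_\theta$ trivializes the mapping torus of $\tau$. Now $p^*(t-1)$ is supported in a disk, on which $[g]-1$ vanishes, so their product is zero. Therefore $p^*(t-1)=[g]^\tau-[g]$, and Lemma \ref{lem:twist} gives $p^*\varepsilon(t-1)=0$. The top cell of $S^{n-1}\times S^1$ splits off stably, so $p^*$ is injective and $\varepsilon(t)=1$.

\emph{Step 3: the first identity.} Expand \eqref{eq:key} using \eqref{eq:norm}. Products of classes that vanish at a point are zero, so
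\[
y=(t-1)+\tr(y)+N(y).
\]
Applying $\varepsilon$ gives $\varepsilon N(y)=0$, which says that $\lambda(y)=-y$.

\emph{Step 4: the second identity.} This is the formula of \cite{BW}; here is a direct argument. Forgetting the action in \eqref{eq:key} gives $\chi=t\chi^2$, so $y=1-t$ non-equivariantly. Let $BG$ be the classifying space of stable spherical fibrations, an infinite loop space under smash product. The mapping torus of $\tau\colon E\to E$ is a spherical fibration over $S^n\times S^1$, and its component in $\pi_{n+1}BG=\pi_n^s$ is $\pm(t-1)$. This fibration is also the transfer, in the cohomology theory $BG$, of the pullback of $X$ along the double cover $S^n\times S^1\to S^n\times S^1$. The connected double cover of the circle has class $2+\eta\in\omega(S^1)$. So the same component is $[X]\eta$, where $[X]\in\pi_nBG=\pi^s_{n-1}$ is $x$. As $2\eta=0$, we get $y=x\eta$.
\end{proof}

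\subsection{Nilpotence on the cokernel of $J$}

The degree zero component $Q_0S^0$ has finite homotopy groups, so it is the product of its $p$-primary factors. Let $Y$ be the factor at $2$. By the same finiteness, maps into $Q_0S^0$ are determined by their restrictions to finite skeleta, and the natural operation $\lambda$ is represented by a self-map of $Q_0S^0$. We write $\lambda\colon Y\to Y$ for its $2$-primary part. We recall two theorems about $Y$.

\emph{Sullivan's splitting} \cite[Chapters V and VIII]{May}, \cite[Chapter 5]{MM}. Localize at $2$, and let $\JJ$ be the fiber of $\psi^3-1\colon BO\to B\Spin$, so that there is a fibration
\[
\Spin\xrightarrow{\ i\ }\JJ\longrightarrow BO.
\]
The unit map $Y\to BO$ of real $K$-theory lifts to an infinite loop map $e\colon Y\to\JJ$. There is a map $\alpha\colon\JJ\to Y$ such that $e\alpha$ is a homotopy equivalence and $\alpha i$ is the $J$-homomorphism, translated to the degree zero component.

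Using the loop sum on $Y$, put
\[
q=\id-\alpha(e\alpha)^{-1}e\colon Y\to Y .
\]
Then $eq\simeq0$ and $q\alpha\simeq0$, and $q$ fixes every class that is killed by $e$.

\emph{The Segal conjecture} \cite{Carlsson}. Let $\Gamma$ be a finite $2$-group and $I(\Gamma)$ the augmentation ideal of its Burnside ring. Sending a $\Gamma$-set to the associated covering of $B\Gamma$ gives an isomorphism of profinite groups
\[
I(\Gamma)\otimes\Z_2\cong[B\Gamma,Y],
\]
where $\Z_2$ denotes the $2$-adic integers.

An element $u$ of this group is determined by its \emph{marks} $u_H\in\Z_2$, which count the fixed points of the subgroups $H\le\Gamma$. All of them are even, because $u_H\equiv u_1=0$ modulo $2$. By Atiyah's theorem \cite{Atiyah}, the image of $u$ in $K(B\Gamma)$ determines its character. Hence $e(u)=0$ implies that $u_H=0$ for all cyclic $H$.

A two-element subset of a $\Gamma$-set is invariant if and only if it is a pair of fixed points or an orbit. This gives
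\begin{equation}\label{eq:marks}
\lambda(u)_\Gamma=\frac{u_\Gamma^2-u_\Gamma}{2}+\sum_{[\Gamma:H]=2}\frac{u_H-u_\Gamma}{2}
\end{equation}
for $\Gamma$-sets. The formula extends to virtual $\Gamma$-sets by \eqref{eq:add}, and to $[B\Gamma,Y]$ by continuity.

\begin{Proposition}\label{prop:nil}
The map $\kappa=q\lambda\colon Y\to Y$ is nilpotent on each group $\pi_nY$.
\end{Proposition}

\begin{proof}
For a finite $2$-group $\Gamma$ put $\Lambda(\Gamma)=\bigcap_m\kappa^m[B\Gamma,Y]$. By compactness, $\kappa$ maps $\Lambda(\Gamma)$ onto itself. We first show that $\Lambda(\Gamma)=0$, by induction on $|\Gamma|$. The trivial group is clear, so let $\Gamma\neq1$.

Let $\rho$ be the real regular representation. The equivariant degree of $-1$ on $S^\rho$ has mark $(-1)^{[\Gamma:H]}$ at $H$. Write this degree as $1-\delta$. Then $\delta\in I(\Gamma)$ has mark $2$ at $\Gamma$ and mark $0$ at every proper subgroup. By induction, any $u\in\Lambda(\Gamma)$ restricts to zero on all proper subgroups, so $u=s\delta$ with $s\in\Z_2$. Also $e(u)=0$, since $u$ lies in the image of $q$. If $\Gamma$ is cyclic, this forces $s=0$.

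Suppose that $\Gamma$ is not cyclic. We claim that $e(\delta)\ne0$. The automorphism $-1$ of the vector bundle associated to $\rho$ gives a map $\gamma\colon B\Gamma\to O$, which the $J$-homomorphism sends to $1-\delta$. On a cyclic subgroup, $\rho$ is an even multiple of a representation, so $\gamma$ is null-homotopic there. Cyclic subgroups detect $H^1(B\Gamma;\Z/2)$, so $\gamma$ lifts to $\Spin$. Thus $-\delta=\alpha(i\gamma)$ is a non-zero class in the image of $\alpha$. Since $e\alpha$ is an equivalence, the claim follows.

The kernel of $e$ is a $\Z_2$-submodule of $[B\Gamma,Y]$, so the claim shows that $s$ is even. The group $\Gamma$ has $2^r-1$ subgroups of index two, with $r\ge2$. By \eqref{eq:marks},
\[
\lambda(u)=(s-2^{r-1})\,u .
\]
This class is killed by $e$, so it equals $\kappa(u)$. Hence $\kappa$ multiplies each element of $\Lambda(\Gamma)$ by an even number. Since $\kappa$ is onto $\Lambda(\Gamma)$, there can be no non-zero element with $s$ of least $2$-adic valuation. So $\Lambda(\Gamma)=0$.

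Now let $Y\to Y_n$ be the $n$-th Postnikov section, which is a $2$-local infinite loop space. By the Barratt--Priddy--Quillen theorem \cite{BP}, for large $l$ the map $B\mathfrak S_l\to Q_0S^0$ is a homology isomorphism in degrees at most $n+1$. Let $\Gamma$ be a Sylow $2$-subgroup of the symmetric group $\mathfrak S_l$. By the transfer, the composite
\[
[Y,Y_n]\to[B\mathfrak S_l,Y_n]\to[B\Gamma,Y_n]
\]
is injective. The compact sets $\kappa^m[B\Gamma,Y]$ decrease to $0$, so for large $m$ they map to zero in the finite group $[B\Gamma,Y_n]$. For such $m$ the composite of $\kappa^m$ with $Y\to Y_n$ is null-homotopic, and $\kappa^m$ vanishes on $\pi_nY$.
\end{proof}

\subsection{Completion of the proof}

It remains to control $\lambda$ on the multiples of $\eta$ that come from $\JJ$.

\begin{Lemma}\label{lem:J}
Let $n>4$ and $w\in\pi_{n-1}\JJ$. Suppose that $n$ is odd, or that $w$ lifts to $\Spin$. Then $z=\alpha(w)\eta$ lies in $\im J$, and $\lambda(z)$ lies in the image of $\alpha$.
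\end{Lemma}

\begin{proof}
If $w=i(\gamma)$, then $z=J(\gamma)\eta=J(\gamma\eta)$. Proposition \ref{prop:swap}, applied to the vector bundle with clutching map $\gamma$, gives $\lambda(z)=-z$. This settles the case in which $w$ lifts.

The operation $\psi^3-1$ is injective on the infinite groups $\pi_{4j}BO$. By Bott periodicity, for odd $n$ the class $w$ therefore lifts unless $n\equiv3$ modulo $8$. In that case $n\geq 11$ and $\pi_nBO=0$, so $w\eta$ lifts to $\Spin$ and $z\in\im J$.

To treat $\lambda(z)$ we reduce to dimension $11$. Let $\MM^m=S^{m-1}\cup_2e^m$ be the Moore space. Adams \cite[Section 12]{Adams} constructed a stable map $\MM^{m+8}\to\MM^m$ that is an isomorphism in $K$-theory, and hence in $KO$-theory. By Freudenthal's theorem it is a map of spaces for $m\ge12$. By the five lemma, its iterate $\MM^{n+1}\to\MM^{12}$ induces a bijection on homotopy classes of maps to $\JJ$. The class $w\eta$ is killed by $2$, so it extends over $\MM^{n+1}$. It therefore factors as $S^n\to\MM^{12}\to\JJ$, and so $\lambda(z)$ factors as $S^n\to\MM^{12}\to Y$. Finally, $\pi_{11}^s=\im J$ and $\pi_{12}^s=0$ \cite{Toda}. Thus $\alpha$ is an isomorphism on $\pi_{11}$, and every map $\MM^{12}\to Y$ factors through $\alpha$.
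\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
Take the sphere family of Lemma \ref{lem:family}. By Proposition \ref{prop:swap} we have $y=x\eta$ and $\lambda(y)=-y$. In particular $y$ is $2$-primary, and we may replace $x$ by its $2$-primary component. Put $w=(e\alpha)^{-1}e(x)$ and $z=\alpha(w)\eta$, so that $q(y)=y-z$. By Lemma \ref{lem:J} we have $q\lambda(z)=0$. Hence
\[
\kappa(y-z)=q\lambda(y)=-q(y)=-(y-z).
\]
Since $\kappa$ is nilpotent, $y=z$. So $y\in\im J$, and Lemma \ref{lem:family} completes the proof.
\end{proof}

\section{Further observations}\label{sec:further}

\subsection{Even dimensions}

The parity of $n$ was used only to apply Lemma \ref{lem:J}. For even $n$ the same proof works whenever $w$ lifts to $\Spin$, and this is automatic unless $n\equiv2$ modulo $8$. For that case we quote the index theorem of Dwyer, Weiss and Williams \cite{DWW}, in the following weak form. For a smooth bundle $P\to B$ of compact manifolds, possibly with boundary, the Becker--Gottlieb transfer of $1\in KO(P)$ is the alternating sum of the flat bundles $H_j(P_b;\R)$ in $KO(B)$.

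\begin{proof}[Proof of Theorem \ref{thm:even}]
Since $bP_{n+1}=0$ for even $n$ \cite{KM}, it is enough to show that $w$ lifts to $\Spin$ when $n\equiv2$ modulo $8$. Consider the bundle $P$ in the proof of Lemma \ref{lem:family}, before the suspensions and with its corners rounded. The transfer of $1$ in stable cohomotopy is $1\pm\chi$. Flat bundles over $M$ are trivial, so the index theorem shows that $y$ maps to zero in $\pi_nBO$. Multiplication by $\eta$ is an isomorphism $\pi_{n-1}BO\to\pi_nBO$, so $x$ maps to zero in $\pi_{n-1}BO$. That is, $e(x)$ lifts to $\Spin$.

The image of $J$ also maps to zero in $\pi_{n-1}BO$ \cite{Adams}. Hence the automorphism $e\alpha$ of the finite group $\pi_{n-1}\JJ$ preserves the image of $\pi_{n-1}\Spin$. It follows that $w=(e\alpha)^{-1}e(x)$ lifts to $\Spin$.
\end{proof}

\end{document}
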